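# Scattering up to the Lieb–Thirring constant for mass-critical fermions, and at the mass-critical endpoint on $\mathbb R^d\times\mathbb T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, the sharp threshold for global existence and scattering for the mass-critical nonlinear Schrödinger equation for fermionic density matrices. It is given by the finite-rank Lieb–Thirring constant, so focusing solutions of arbitrarily large mass scatter. We also prove large-data scattering for the defocusing mass-critical equation on $\mathbb R^d\times\mathbb T$, and with one harmonically confined direction, for all $d\ge3$. Both results follow from one theorem on Hilbert-space-valued equations.

## 1. Introduction

Throughout, $p=4/d$ and $r=2+p$.

### 1.1. Fermions

Consider
$$i\partial_t\gamma=[-\Delta-\mu\rho_\gamma^{2/d},\gamma],\qquad \rho_\gamma(x)=\gamma(x,x),\tag{1.1}$$
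for a trace-class operator $\gamma$ on $L^2(\mathbb R^d)$ obeying the Pauli principle $0\le\gamma\le1$. Diagonalize $\gamma(0)=\sum\lambda_j|\psi_j\rangle\langle\psi_j|$ with $\lambda_1\ge\lambda_2\ge\cdots$. By a solution we mean $\gamma(t)=\sum|u_j(t)\rangle\langle u_j(t)|$, where the $\ell^2$-valued function $u=(u_j)$ lies in $C_tL^2_x\cap L^r_{t,x}$ locally in time and solves
$$i\partial_tu_j+\Delta u_j=-\mu\Big(\sum_k|u_k|^2\Big)^{2/d}u_j,\qquad u_j(0)=\sqrt{\lambda_j}\,\psi_j.\tag{1.2}$$

For an integer $Z\ge1$ let $\mathcal D_Z=\{0\le\gamma\le1,\ \operatorname{Tr}\gamma\le Z\}$ and
$$\kappa_Z=\inf\frac{\sum_j\|\nabla\psi_j\|_2^2}{\int(\sum_j|\psi_j|^2)^{1+2/d}},\qquad \mu_Z=\Big(1+\frac2d\Big)\kappa_Z.$$
The infimum is over orthonormal families of at most $Z$ functions in $H^1$. The Lieb–Thirring inequality [LT] says that $\mu_Z\downarrow\mu_\infty>0$.

**Previous results.**

- For rank-one data, (1.2) is the scalar equation. Dodson proved scattering in the defocusing case [D1] and below the ground-state mass [D2].
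- Large-data scattering is known for several mass-critical systems with polynomial nonlinearity. These include defocusing resonant systems in $d=1,2$ [CGZ, YZ1, YZ2] and finite cubic systems with nonnegative potential in $d=2$ [W]. A focusing cubic system in $d=2$ is treated under a bound on the total mass in [CGHY].
- For density matrices, [HKY] proves a global existence versus blow-up dichotomy for the three-dimensional cubic system. Perturbative scattering results for Hartree equations appear in [LS, CHP]. The stationary theory of (1.1) is developed in [FGL].

To our knowledge, the scattering threshold for (1.1) was not known beyond rank one.

**Theorem 1.** *Let $d\ge1$, $Z\ge1$ and $\mu\in\mathbb R$.*

1. *If $\mu<\mu_Z$, every solution with $\gamma(0)\in\mathcal D_Z$ is global and satisfies $\iint\rho_\gamma^{1+2/d}\,dx\,dt\le C(d,\mu,Z)$. Moreover $e^{-it\Delta}\gamma(t)e^{it\Delta}$ converges in trace norm as $t\to\pm\infty$.*
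2. *If $\mu\ge\mu_Z$, then $\mathcal D_Z$ contains a nonzero stationary state and data that blow up in finite time.*

No regularity, symmetry or finite-rank assumption is made. A criterion based on total mass alone could reach only $\mu<\mu_1Z^{-2/d}$. This tends to zero as $Z\to\infty$, whereas $\mu_Z\ge\mu_\infty$.

For $d\ge3$ one has $\kappa_Z>\lim\kappa_Z$ for every $Z$ [FGL, Theorem 6(iii)]. Hence:

**Corollary.** *Let $d\ge3$. All trace-class data $0\le\gamma(0)\le1$ give global scattering solutions if and only if $\mu\le\mu_\infty$.*

For $d=1$, the sharp inequality in the recent preprint [1D] gives $\mu_Z=3\pi^2/4$ for every $Z$.

### 1.2. One confined direction

Let $(\mathbb M,A)$ be $(\mathbb T,-\partial_y^2)$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, or $(\mathbb R,-\partial_y^2+y^2)$. Consider
$$i\partial_tu+\Delta_xu-Au=|u|^{4/d}u\quad\text{on }\mathbb R^d\times\mathbb M.\tag{1.3}$$
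Put $X=D((1+A)^{1/2})$. The energy space is $\mathcal H=L^2_xX\cap H^1_xL^2_y$.

On $\mathbb R^d\times\mathbb T$, Tzvetkov and Visciglia [TV] proved scattering for the nonlinearity $|u|^\alpha u$ with $4/d<\alpha<4/(d-1)$. See [ACS] for harmonic confinement. The endpoint $\alpha=4/d$ is predicted by the heuristics of Hani and Pausader [HP]. It was known for $d=1$ [CGZ, M] and $d=2$ [CGYZ, CGGLS], where the nonlinearity is a polynomial. The higher-dimensional, non-algebraic problem is raised in [YZ2]. We settle all the remaining dimensions.

**Theorem 2.** *Let $d\ge3$ and $u(0)\in\mathcal H$. The solution of (1.3) satisfies $\|u\|_{L^r_{t,x}X}\le C(\|u(0)\|_{\mathcal H})$, and $e^{-it(\Delta_x-A)}u(t)$ converges in $\mathcal H$ as $t\to\pm\infty$.*

### 1.3. The general theorem

Let $H$ be a separable complex Hilbert space with norm $|\cdot|$ and inner product linear in the first argument. Let $G:H\to\mathbb R$ be $C^1$, and define $F$ by $G'(v)w=\operatorname{Re}\langle F(v),w\rangle$. Assume
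$$G(\zeta v)=|\zeta|^rG(v)\quad(\zeta\in\mathbb C),\qquad |F(v)-F(w)|\lesssim(|v|+|w|)^p|v-w|.\tag{1.4}$$
Then $F(\zeta v)=|\zeta|^p\zeta F(v)$ and $\langle F(v),v\rangle=rG(v)$. We study
$$i\partial_tu+\Delta u=F(u)\quad\text{in }\mathcal L=L^2(\mathbb R^d;H).\tag{1.5}$$
Write $L^q(I)=L^q(I\times\mathbb R^d;H)$.

**Theorem 3.** *Let $d\ge1$, and let $\mathcal A\subset\mathcal L$ have the following properties.*

- **(A1)** *$\mathcal A$ is bounded, weakly closed, and invariant under every linear contraction of $L^2(\mathbb R^d)$ acting componentwise.*
- **(A2)** *$\mathcal A$ is invariant under the flow of (1.5).*
- **(A3)** *For some $\delta\in(0,1)$, $(1-\delta)\|\nabla f\|_2^2+2\int G(f)\ge0$ for all $f\in\mathcal A\cap H^1$.*
- **(A4)** *There are finite-rank orthogonal projections $\Pi_l$ on $H$ such that, for each $\Lambda$, $\|(1-\Pi_l)u\|_{L^r(I)}\to0$ as $l\to\infty$, uniformly over $\mathcal A$-valued solutions with $\|u\|_{L^r(I)}\le\Lambda$.*

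*Then all solutions with data in $\mathcal A$ are global, scatter in $\mathcal L$, and satisfy $\|u\|^r_{L^r(\mathbb R)}\le C_{\mathcal A}\|u(0)\|_2^2$.*

**Method and credit.** The starting point is the idea of Cheng, Guo and Zhao [CGZ]. One views the problem as a vector-valued mass-critical equation, and measures scattering in a norm weak enough for the discrete variable to be compact. Large-scale profiles on a waveguide are then described by a resonant system. For fermions, the compactness comes from the conserved spectrum of $\gamma$, and (A1) reflects the fact that the Pauli principle survives localization.

The minimal counterexample scheme is that of [KM, TVZ]. Long-time Strichartz estimates, the dichotomy between Sections 5 and 6, the Morawetz weight and the flattening of the frequency scale are Dodson's ideas [D1, D2]. Interaction identities come from [CKSTT]. Their use for bilinear estimates follows [PV, IT]; translated bilinear norms for forced high-frequency waves also appear in [W].

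The main new tool is Proposition 4.2, a long-time estimate valid in every dimension under (1.4) alone. Dodson's theorems are not used as input.

## 2. Preliminaries

Let $\|\cdot\|_{S(I)}$ be the maximum of the norms of $L^\infty_tL^2_x$, $L^r_{t,x}$ and, when $d\ge3$, $L^2_tL_x^{2d/(d-2)}$. Let $S'$ be the sum of the spaces with the conjugate exponents. The Strichartz estimate [KT]
$$\|w\|_S\lesssim\|w(t_0)\|_2+\|(i\partial_t+\Delta)w\|_{S'}$$
extends to $H$-valued functions by Minkowski's inequality. The usual local theory [Ca, KV] uses only this estimate and (1.4). It gives the following.

- There is a unique maximal solution, and its mass $\|u(t)\|_2^2$ is conserved.
- If the free evolution of the data is small in $L^r(I)$, the solution exists on $I$ and has at most twice that norm.
- The mass and the $L^r$ norm control the $S$ norm. A finite $L^r$ norm on a half-lifespan implies global existence and scattering in that direction.
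- Near a solution with finite $L^r(I)$ norm, the solution map is defined and Lipschitz from $\mathcal L$ to $S(I)$.

Applied to translates, the last fact propagates $H^1$ regularity. For $H^1$ solutions the energy $E(u)=\int\frac12|\nabla u|^2+G(u)$ is conserved. To see this, let $P$ be a smooth frequency cutoff and $e=PF(u)-F(Pu)$. Then
$$\tfrac d{dt}E(Pu)=\operatorname{Re}\int\langle\nabla Pu,-i\nabla e\rangle+\langle F(Pu),-ie\rangle.$$
As $P\to1$, on compact time intervals $\nabla Pu\to\nabla u$ in $L^r$ and $\nabla e\rightharpoonup0$ in $L^{r'}$. Also $F(Pu)$ is bounded and $e\to0$ in $L^2$, because $u\in L^{2+2p}_{t,x}$ by Sobolev embedding.

If $(i\partial_t+\Delta)v=f$, then $m=|v|^2$ and $\mathbf j=\operatorname{Im}\langle\nabla v,v\rangle$ satisfy
$$\partial_tm=-2\operatorname{div}\mathbf j+2\operatorname{Im}\langle f,v\rangle,\tag{2.1}$$
$$\partial_t\mathbf j_k=-2\sum_l\partial_l\operatorname{Re}\langle\partial_kv,\partial_lv\rangle+\tfrac12\partial_k\Delta m+2\operatorname{Re}\langle f,\partial_kv\rangle-\partial_k\operatorname{Re}\langle f,v\rangle.\tag{2.2}$$
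When $f=F(v)$, the source terms are $0$ and $-p\,\partial_kG(v)$ respectively. In that case, for a smooth odd gradient field $a=a(x-x')$, bounded with all its derivatives,
$$\frac d{dt}\iint a\cdot\mathbf j(x)m(x')=\iint\nabla a:B-\tfrac12(\Delta\operatorname{div}a)\,m(x)m(x')+p(\operatorname{div}a)\,G(v(x))m(x'),\tag{2.3}$$
where
$$B_{kl}=\operatorname{Re}\langle\partial_kv,\partial_lv\rangle(x)m(x')+m(x)\operatorname{Re}\langle\partial_kv,\partial_lv\rangle(x')-\mathbf j_k(x)\mathbf j_l(x')-\mathbf j_l(x)\mathbf j_k(x').$$
Since $|\eta\cdot\mathbf j|^2\le m|\eta\cdot\nabla v|^2$ for every $\eta\in\mathbb R^d$,
$$B\ge0,\qquad|\mathbf j(x)m(x')-m(x)\mathbf j(x')|^2\le m(x)m(x')\operatorname{tr}B.\tag{2.4}$$

## 3. Profiles and a minimal solution

Let $\mathcal G$ be the group of symmetries
$$(gU)(t,x)=\lambda^{-d/2}e^{i(\vartheta+x\cdot\xi-t|\xi|^2)}U\Big(\frac{t-t_0}{\lambda^2},\frac{x-x_0-2t\xi}\lambda\Big).$$
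It acts isometrically on $L^r$, and unitarily on data through $ge^{it\Delta}\phi=e^{it\Delta}g\phi$. Let $\mathcal G_0$ be the subgroup with $t_0=0$.

A *frame* is a sequence in $\mathcal G$. Two frames are *equivalent* if $g_n^{-1}g_n'$ converges, and *orthogonal* if it leaves every compact set. We use three standard scalar facts [MV, CK, BV, KV].

- Every bounded sequence $\phi_n$ in $L^2(\mathbb R^d)$ has a subsequence, frames $g_n^j$ and profiles $\phi^j$ such that $\lim_J\limsup_n\|e^{it\Delta}(\phi_n-\sum_{j\le J}g_n^j\phi^j)\|_{L^r}=0$.
- A sequence leaving every compact subset of $\mathcal G$ tends to zero in the weak operator topology of $L^2$.
- Free solutions with bounded $L^2$ data are precompact in $L^2_{\rm loc}(\mathbb R^{1+d})$, by local smoothing.

**Lemma 3.1.** *Let $(i\partial_t+\Delta)u_n=f_n$ on $I_n=[0,T_n]$, with $\|u_n(0)\|_2+\|f_n\|_{L^{r'}(I_n)}$ bounded. Suppose $\sup_n\|(1-\Pi_l)u_n\|_{L^r(I_n)}\to0$ for some finite-rank orthogonal projections $\Pi_l$. Along a subsequence there are countably many orthogonal frames $g_n^j$ such that $U_n^j=(g_n^j)^{-1}u_n$ have the following properties.*

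1. *Their time intervals converge to a possibly empty open interval $I^j$. There $U_n^j\to U^j$ in $L^2_{\rm loc}$ and almost everywhere, and $U^j_n(t)\rightharpoonup U^j(t)$ for each $t$.*
2. *We have $(g_n^j)^{-1}u_n(0)\rightharpoonup\phi^j$ with $\sum_j\|\phi^j\|_2^2\le\liminf\|u_n(0)\|_2^2$. If $f^j$ is the weak $L^{r'}$ limit of the transformed sources, then*
$$U^j(t)=e^{it\Delta}\phi^j-i\int_{\inf I^j}^te^{i(t-s)\Delta}f^j(s)\,ds.$$
3. *$\limsup_n\|u_n\|_{L^r(I_n)}^r\le\sum_j\|U^j\|^r_{L^r(I^j)}$.*

*Proof.* Split $I_n$ into $k$ intervals on which $\|f_n\|_{L^{r'}}^{r'}\lesssim1/k$. On each, replace $u_n$ by the free solution with the same initial value. By Strichartz, the total error in $L^r(I_n)$ is $O(k^{1/r-1/r'})$, which tends to zero. After applying $\Pi_l$, we see that $u_n$ is approximated in $L^r$, uniformly in $n$, by functions built from finitely many scalar free solutions restricted to intervals.

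Apply the scalar decomposition to these countably many sequences, and diagonalize. We may assume that any two resulting frames are equivalent or orthogonal. Keep one frame from each class. Then for each $\eta>0$ there are $J$ and $0\le\Psi\in L^r(\mathbb R^{1+d})$ with
$$|u_n|\le\max_{j\le J}|g_n^j\Psi|+e_n,\qquad e_n\ge0,\qquad\limsup_n\|e_n\|_{L^r}\le\eta.\tag{3.1}$$

Extend $U_n^j$ by zero. The same approximation shows that $(U_n^j)_n$ is precompact in $L^2_{\rm loc}$. Extract so that it converges there and almost everywhere, the endpoints converge in $[-\infty,\infty]$, and the transformed data and sources converge weakly.

Test Duhamel's formula against a fixed free solution, which belongs to $L^r$. This gives weak convergence at each time and the formula in 2. The inequality in 2 is Bessel's inequality for orthogonal frames.

Finally, by dominated convergence,
$$\iint\min\big(|u_n|,\max_{j\le J}|g_n^j\Psi|\big)^r\le\sum_{j\le J}\iint\min(|U_n^j|,\Psi)^r\longrightarrow\sum_{j\le J}\iint\min(|U^j|,\Psi)^r.$$
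Together with (3.1), this proves 3. ∎

We begin the proof of Theorem 3. Let $m_c>0$ be the supremum of those $m_0$ for which $\mathcal A$-valued solutions of mass at most $m_0$ have uniformly bounded $L^r$ norm. For $m_0<m_c$, small-data theory improves this bound to $\|u\|_{L^r}^r\le C_{m_0}\|u\|_2^2$. It therefore suffices to prove $m_c=\infty$. **Assume $m_c<\infty$.**

**Lemma 3.2.** *Let $u_n$ be $\mathcal A$-valued solutions with $\limsup\|u_n\|_2^2\le m_c$, whose $L^r$ norms on both $t\ge0$ and $t\le0$ tend to infinity. Modulo $\mathcal G_0$, a subsequence of $u_n(0)$ converges in $\mathcal L$ to a function of mass $m_c$.*

*Proof.* Suppose that all subsequential weak limits of $g_n^{-1}u_n(0)$, for all frames, have mass at most some $m_0<m_c$. Apply Lemma 3.1 on intervals with $\|u_n\|_{L^r([0,T_n])}=\Lambda$, using (A4). Almost everywhere convergence gives $f^j=F(U^j)$. So $U^j$ is an $\mathcal A$-valued solution of mass $\|\phi^j\|_2^2$. Hence $\Lambda^r\le C_{m_0}m_c$, which is false for large $\Lambda$. The supposition therefore fails along every subsequence.

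In particular, along a subsequence $g_n^{-1}u_n(0)\rightharpoonup\phi$ with $\|\phi\|_2^2>m_c/2$. After further extraction, any other frame is equivalent or orthogonal to this one. Its weak limit then has mass $\|\phi\|_2^2$ or at most $m_c-\|\phi\|_2^2$. The first paragraph now forces $\|\phi\|_2^2=m_c$, so the convergence is strong.

Thus $u_n(0)=h_ne^{is_n\Delta}(\phi+o(1))$ with $h_n\in\mathcal G_0$. If $|s_n|\to\infty$, the free evolution is small on a half-line, contrary to the hypothesis. So a subsequence of $s_n$ converges. ∎

Let $\mathcal C$ be the set of data in $\mathcal A$ of mass $m_c$ whose solutions have infinite $L^r$ norm in both directions. Take solutions of mass at most $m_c+1/n$ with diverging norms, and bisect their norms by a time translation. Lemma 3.2 and continuous dependence show that $\mathcal C$ is nonempty and compact modulo $\mathcal G_0$. It is invariant under the flow.

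Every nonzero function has a nonzero Gaussian coefficient. Hence, for small $\eta>0$,
$$\mathcal K=\Big\{f\in\mathcal C:\Big|\int f(x)e^{-|x|^2}dx\Big|\ge\eta\Big\}$$
meets every $\mathcal G_0$-orbit in $\mathcal C$. The set $\mathcal K$ is compact, because divergent symmetries tend weakly to zero. Fix $\tau>0$ so that the solutions with data in $\mathcal K$ form a compact subset of $C([0,\tau];\mathcal L)\cap S([0,\tau])$.

At time $\tau$, such a solution equals $hf'$ with $f'\in\mathcal K$. The symmetry $h$ stays in a fixed compact subset of $\mathcal G_0$, again because divergent symmetries tend weakly to zero. Iterating gives a solution $u$ on consecutive *blocks* $J_k=[t_k,t_{k+1}]$ with
$$u(t_k,x)=e^{i\vartheta_k+ix\cdot\xi_k}N_k^{d/2}f_k(N_k(x-x_k)),\qquad f_k\in\mathcal K,$$
$$|J_k|=\tau N_k^{-2},\qquad N_{k+1}\sim N_k,\qquad|\xi_{k+1}-\xi_k|\lesssim N_k.\tag{3.2}$$

We may assume that $k$ ranges over a half-line and $\sup N_k<\infty$. Indeed, if $N_k$ is unbounded, shift the index to successive record values. The functions $f_k$ and the transition symmetries lie in compact sets. A diagonal limit gives such a solution indexed by $k\le0$, with $N_k\le N_0$. The remaining arguments do not depend on the direction of time, so we write them for $k\ge0$.

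## 4. The long-time estimate

Implicit constants may now depend on $G$, $\mathcal A$ and $\mathcal K$. A *window* $I$ is a finite union of consecutive blocks. Put
$$K(I)=\sum_{J_k\subset I}N_k,\qquad N_I=\max_{J_k\subset I}N_k,\qquad V=|u|^p,\qquad\xi(t)=\xi_k\ \text{ on }[t_k,t_{k+1}),$$
and
$$\|f\|_{Y(I)}=\max\Big\{\|f\|_{S(I)},\ \sup_{z\in\mathbb R^d}\|V(t,x+z)^{1/2}f(t,x)\|_{L^2(I)}\Big\}.$$
This norm is monotone in $|f|$ and invariant under spatial translation. Its square is subadditive over partitions of $I$. On a single block it is equivalent to the $S$ norm, by Hölder's inequality.

Fix a real radial Schwartz function $\varphi$ with $0\le\hat\varphi\le1$, $\hat\varphi=1$ on $|\xi|\le1$ and $\hat\varphi=0$ on $|\xi|\ge2$. Write $\varphi_M=M^d\varphi(M\cdot)$ and
$$T_hf=e^{ih\cdot\xi(t)}f(t,x-h),\quad P_M=\int\varphi_M(h)T_h\,dh,\quad Q_M=1-P_M,\quad D=\nabla-i\xi(t).$$
Thus $P_M$ has symbol $\hat\varphi((\xi-\xi(t))/M)$, and $T_hF(u)=F(T_hu)$. Set
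$$\alpha_I(M)=\|Q_Mu\|_{Y(I)},\qquad\beta_I(M)=\sum_{j\ge0}2^{-j}\alpha_I(2^{-j}M).$$
These quantities are finite, and they are covariant under the symmetries.

A dyadic decomposition and Minkowski's inequality give
$$\|DP_Mu\|_Y\lesssim M\beta_I(M),\quad\|(T_h-1)P_Mu\|_Y\lesssim M|h|\beta_I(M),\quad\|(T_h-1)u\|_Y\lesssim(1+M|h|)\beta_I(M).\tag{4.1}$$

Two identities replace any expansion of the nonlinearity. The first is
$$Q_MF(u)=\int\varphi_M(h)\big(F(u)-F(T_hu)\big)dh,\qquad|F(u)-F(T_hu)|\lesssim(V+V(\cdot-h))|(T_h-1)u|.\tag{4.2}$$
The second concerns the mass defect $\sigma_M=2\operatorname{Im}\langle P_MF(u),P_Mu\rangle$. Since $\varphi$ is real and $\operatorname{Im}\langle F(v),v\rangle=0$, symmetrization gives
$$\sigma_M=-\iint\varphi_M(h)\varphi_M(h')\operatorname{Im}\langle F(T_hu)-F(T_{h'}u),\,T_hu-T_{h'}u\rangle\,dh\,dh'.$$
By (1.4) and (4.1),
$$\|\sigma_M\|_{L^1(I)}\lesssim\beta_I(M)^2.\tag{4.3}$$

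By compactness, there is a bounded function $\omega$ with $\omega(0+)=0$ such that
$$\alpha_{J_k}(M)\le\omega(N_k/M).\tag{4.4}$$
Replace $\omega(s)$ by $\sup_{s'}\omega(s')\min\{1,(s/s')^{1/4}\}$. Then, in addition, $\omega$ is nondecreasing and $\omega(\lambda s)\le\lambda^{1/4}\omega(s)$ for $\lambda\ge1$.

**Lemma 4.1.** *For each sufficiently small $c>0$, the following holds for all sufficiently small $\varepsilon>0$. Suppose $K(I)\le\varepsilon M$, $\beta_I(cM)\le c$, and $\xi_k=0$ for some block of $I$. Let $Q$ have symbol $1-\hat\varphi(4\xi/M)$. If*
$$(i\partial_t+\Delta)w=f,\qquad|f|\lesssim(V+V(\cdot-h))|f_0|$$
*on $I$, then for every $t_*\in I$,*
$$\|Qw\|_{Y(I)}\lesssim\|Qw(t_*)\|_2+c^{1/2}\|f_0\|_{Y(I)}.$$
*The constant is independent of $c,\varepsilon,I,M,h$.*

*Proof.* Rescale so that $cM=1$. For small $\varepsilon$, (3.2) gives $K(I)\le1$ and $|\xi(t)|\le1$. So $v=P_1u$ has Fourier support in $|\xi|\le3$. For $1\le i\le d$ define
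$$\theta_i(t,s)=\int\arctan(s-x_i)|v|^2dx,\qquad\nu_i=\partial_s\theta_i=\int\langle s-x_i\rangle^{-2}|v|^2dx,$$
and let $W(t,x)=\min_i\nu_i(t,x_i)$. Then
$$|\theta_i|+\nu_i\lesssim1,\qquad|\partial_s^2\nu_i|\lesssim\nu_i,\qquad\nu_i(s+s')\lesssim\langle s'\rangle^2\nu_i(s).$$
For a weight with the last property, convolution with a fixed Schwartz kernel, $L^1$-rescaled to any length at most one, is uniformly bounded on the weighted $L^2$ space. We call this the *weighted convolution bound*.

*Step 1: splitting the potential.* We claim that $V\lesssim W+V_2$ with $V_2\ge0$ and
$$\|V_2\|_{L^{r/p}_{t,x}}\le c\quad(d\le2),\qquad\|V_2\|_{L^\infty_tL^{d/2}_x}\le c\quad(d\ge3).\tag{4.5}$$

Let $d\le2$, so that $p\ge2$. Since $v=\varphi_3*v$, we have $|v|^p\lesssim|v|^2\lesssim W$. Take $V_2=|Q_1u|^p$ and use $\beta_I(1)\le c$.

Let $d\ge3$ and take $V_2=(V-W)_+$. On $J_k$, undo the symmetry and put $\Lambda=1/N_k\ge c/\varepsilon$. Then $u(t)$ becomes a function $\phi$ in a fixed compact set, and $V$ becomes $|\phi|^p$. Rescaled in the same way as $V$, the weight $\nu_i$ becomes
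$$\Lambda\int\Lambda\langle\Lambda(s-x_i)\rangle^{-2}|\varphi_\Lambda*\phi|^2dx.$$
Suppose $\phi_n\to\phi$ and $\Lambda_n\to\infty$. The integral converges in $L^1_s$ to $\pi$ times the $i$th marginal of $|\phi|^2$. This marginal is positive at $x_i$ for almost every $x$ with $\phi(x)\ne0$. Along a subsequence, the rescaled $W$ therefore tends to infinity almost everywhere on $\{\phi\ne0\}$. Since $V_2^{d/2}\le|\phi_n|^2$, dominated convergence gives $\|V_2\|_{d/2}\to0$. This proves (4.5) for small $\varepsilon$.

*Step 2: smoothing with weight $W$.* Write $\|w\|_W=\sup_z\|W(\cdot+z)^{1/2}w\|_{L^2(I)}$. In this step the source $f$ is arbitrary.

Decompose $Q$ into smooth multipliers supported where $|\xi|\sim|\xi_i|\sim M'$, with $M'=M,2M,4M,\dots$ and $1\le i\le d$. Let $w',f'$ be the corresponding pieces of $w,f$, and put
$$\mathcal E=\sup_z\int_I\int|f(t,x)|\,|w'(t,x+z)|\,dx\,dt.$$
By (2.1), $\|w'\|_{L^\infty L^2}^2\lesssim\|w'(t_*)\|_2^2+\mathcal E$.

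Inside each block, (2.1) for $v$ and the weighted convolution bound for $\partial_iv=\partial_i\varphi_3*v$ give
$$|\partial_t\theta_i|\lesssim\nu_i+\|\sigma_1(t)\|_{L^1_x}.$$
The last term has time integral $O(1)$, by (4.3). The jumps of $\theta_i$ at the times $t_k$ are $O(N_k)$ in $L^\infty$, so they also sum to $O(1)$.

Integrate the $i$th component of (2.2) for $w'$ against $\theta_i(t,x_i+z_i)$. With $\nu=\nu_i(t,x_i+z_i)$ we obtain
$$\iint\nu|\partial_iw'|^2\lesssim\iint\nu\big(|w'|^2+|w'||\partial_iw'|\big)+M'\|w'\|_{L^\infty L^2}^2+M'\mathcal E.$$
The Fourier support of $w'$ and the weighted convolution bound give $\int\nu|w'|^2\lesssim M'^{-2}\int\nu|\partial_iw'|^2$. Since $M'\ge1/c$, the first term on the right can be absorbed. Hence
$$\|w'\|_W^2\lesssim M'^{-1}\big(\|w'(t_*)\|_2^2+\mathcal E\big).\tag{4.6}$$

Use $\mathcal E\le\|f\|_{S'}\|w'\|_S$ and Strichartz, and sum over the pieces. This gives
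$$\|Qw\|_W\lesssim c^{1/2}\big(\|Qw(t_*)\|_2+\|f\|_{S'}\big).\tag{4.7}$$
If instead $w(t_*)=0$ and $f=W(\cdot+z)^{1/2}f_1$, then
$$\|Qw\|_W\lesssim c\|f_1\|_{L^2},\qquad\|Qw\|_S\lesssim c^{1/2}\|f_1\|_{L^2}.\tag{4.8}$$
The first bound follows from (4.6) and $\mathcal E\le\|f_1\|_{L^2}\|w'\|_W$. The second is dual to (4.7): split $I$ at $t_*$, and note that the Duhamel operators based at the two ends of an interval are adjoint to each other.

*Step 3: conclusion.* By (4.5) and Hölder,
$$\|\cdot\|_Y\lesssim\|\cdot\|_W+\|\cdot\|_S,\qquad\|V_2(\cdot+z)^{1/2}f_2\|_{S'}\lesssim c^{1/2}\|f_2\|_{L^2}.$$
The source in the lemma is a sum of terms $W(\cdot+z)^{1/2}f_1$ and $V_2(\cdot+z)^{1/2}f_2$, with $z\in\{0,-h\}$ and $\|f_1\|_{L^2}+\|f_2\|_{L^2}\lesssim\|f_0\|_Y$. Apply (4.8) to the first kind. Apply (4.7) and Strichartz to the second kind and to the initial value. ∎

In the setting of the lemma $|\xi(t)|\le cM\le M/8$. Therefore
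$$Q_M=Q_MQ,\qquad Q=QQ_{M/16},\qquad1-Q=(1-Q)P_M.\tag{4.9}$$

**Proposition 4.2.** *For every window $I$ and every $M>0$,*
$$\beta_I(M)\lesssim\big(1+K(I)/M\big)^{1/2}\,\omega(N_I/M).$$

*Proof.* For suitable $C_0\ge1$ and $\varepsilon>0$, we prove by induction on the number of blocks that
$$\alpha_I(M)\le C_0\,\omega(N_I/M)\quad\text{whenever }K(I)\le\varepsilon M.\tag{4.10}$$
For one block this is (4.4).

Assume (4.10) for windows with fewer blocks than $I$. By splitting off one block, every window $I'\subset I$ with $K(I')\le\varepsilon M'$ satisfies $\alpha_{I'}(M')\le2C_0\omega(N_I/M')$. This includes $I'=I$.

For any $M'$, a greedy partition divides $I$ into $O(1+K(I)/(\varepsilon M'))$ windows, each of which is a single block or has $K\le\varepsilon M'$. Summing squares,
$$\alpha_I(M')\lesssim C_0\big(1+K(I)/(\varepsilon M')\big)^{1/2}\omega(N_I/M').\tag{4.11}$$
If $K(I)\le\varepsilon M$ and $M'\le M$, the right side is $\lesssim C_0(M/M')^{3/4}\omega(N_I/M)$. Consequently
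$$\beta_I(M)\lesssim C_0\,\omega(N_I/M),\qquad\beta_I(cM)\lesssim C_0c^{-3/4}\omega(\varepsilon).\tag{4.12}$$

For $\varepsilon$ small in terms of $c$ and $C_0$, Lemma 4.1 applies after a Galilean transformation. Write $QF(u)=QQ_{M/16}F(u)$ and use (4.2). Apply the lemma for each $h$, and integrate in $h$ using (4.1). The initial term is controlled by (4.4) and (4.9). We get
$$\alpha_I(M)\lesssim\|Qu\|_Y\lesssim\omega(N_I/M)+c^{1/2}\beta_I(M).$$
Thus $\alpha_I(M)\le C_1(1+c^{1/2}C_0)\,\omega(N_I/M)$, with $C_1\ge1$ independent of $C_0,c,\varepsilon$.

Choose $C_0=2C_1$, then any sufficiently small $c\le C_0^{-2}$, and then $\varepsilon$. This closes the induction. Now (4.11) holds for every window, and summing it over dyadic $M'\le M$ proves the proposition. ∎

## 5. The case $\sum N_k<\infty$

Fix $k$, and put $K_k=\sum_{l\ge k}N_l$ and $M=K_k/\varepsilon$. Make a Galilean transformation so that $\xi_k=0$. By (4.12), Lemma 4.1 applies on each window $I=J_k\cup\dots\cup J_l$, and $\beta_I(M)\lesssim1$.

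The function $w=u(\cdot-h)-u$ has source
$$e^{-ih\cdot\xi(t)}\big(F(T_hu)-F(u)\big)+\big(e^{-ih\cdot\xi(t)}-1\big)F(u).$$
Treat the second term with (4.9), (4.2) and $|\xi(t)|\le M$. The lemma gives
$$\|Qw\|_Y\lesssim\|Qu(t_l)\|_2+c^{1/2}\|(T_h-1)u\|_Y+M|h|.$$
On the other hand,
$$(T_h-1)u=(1-Q)(T_h-1)P_Mu+e^{ih\cdot\xi(t)}Qw+(e^{ih\cdot\xi(t)}-1)Qu.$$
So $\|(T_h-1)u\|_Y\le\|Qw\|_Y+CM|h|$, by (4.1) and (4.9). With $c$ chosen small enough, absorption yields
$$\|Qw(t_k)\|_2\lesssim\|Qu(t_l)\|_2+M|h|.$$

As $l\to\infty$ we have $N_l\to0$, so the first term on the right tends to zero by (4.4). Since $h$ is arbitrary, $u(t_k)\in H^1$. In the original variables,
$$\|(\nabla-i\xi_k)u(t_k)\|_2\lesssim K_k.$$

By (3.2), $\xi_k$ converges, and a Galilean transformation makes the limit zero. Then $|\xi_k|\lesssim K_k$, so $\|\nabla u(t_k)\|_2\to0$. The Gagliardo–Nirenberg inequality and energy conservation give $E(u)=0$. But (A3) gives $E(u)\ge\frac\delta2\|\nabla u\|_2^2$. Hence $u=0$, a contradiction.

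## 6. The case $\sum N_k=\infty$

Since $N_k$ is bounded, there are windows with $N_I/K(I)\to0$. Rescale so that $K(I)=1$, and put $\eta=\omega(N_I)\to0$. Proposition 4.2 gives $\beta_I(1)\lesssim\eta$.

Let $v=P_1u$, with densities $m,\mathbf j$. By (A1), $v(t)\in\mathcal A$. Inside each block,
$$(i\partial_t+\Delta)v=F(v)+e,\qquad e=-Q_1F(u)+F(u)-F(v).$$
For every $f$,
$$\int_I\int|e||f|\lesssim\eta\|f\|_{Y(I)}.\tag{6.1}$$
This follows from (4.1), (4.2), the bound $|F(u)-F(v)|\lesssim(V+|v|^p)|Q_1u|$, and the estimate $\iint|v|^p|f|^2\lesssim\|f\|_Y^2$. The last estimate follows from Jensen's inequality for $d\le2$ and from Hölder's inequality for $d\ge3$.

### The functional and its errors

Let $0\le\chi\le1$ be a nonzero radial nonincreasing function in $C_c^\infty$, to be chosen. Put
$$\Phi=\frac{\chi^2*\chi^2}{\int\chi^4},\qquad\Phi_1=\frac{\chi^r*\chi^2}{\int\chi^4},\qquad a(z)=z\int_0^1\Phi(sz)\,ds.$$
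The field $a$ is odd and bounded with all its derivatives. Since $\Phi$ is radial and nonincreasing,
$$\nabla a\ge\Phi\,\mathrm{Id},\qquad(z\cdot\nabla)a=z\Phi,\qquad\operatorname{div}a(0)=d.$$

Let $n(t)>0$ be Lipschitz, with $n\lesssim N_k$ on $J_k$. Writing $z=x-x'$, set
$$\mathcal M(t)=\iint a(n(t)z)\cdot\mathbf j(x)\,m(x')\,dx\,dx'.$$
Because $a$ is odd, we may replace $\mathbf j$ here by $\operatorname{Im}\langle Dv,v\rangle$. Hence $|\mathcal M|\lesssim\eta$ by (4.1).

At $t_k$, the symbol of $P_1$ changes by $O(N_k)$, and only where $\frac12\le|\xi-\xi_k|\le3$. By (4.4), $\mathcal M$ jumps by $O(N_k\eta)$. These jumps sum to $O(\eta)$.

By (2.1) and (2.2), the total contribution of $e$ to $\int_I\mathcal M'$ is at most a constant times
$$\int_I\int|e|\big(|Dv|+n|v|\big)+\|Dv\|_{L^\infty L^2}\|\sigma_1\|_{L^1(I)}.$$
This is $O(\eta)$, by (6.1), (4.1), (4.3) and $\|nv\|_Y^2\lesssim\sum N_k^2\le1$.

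### The main terms

Put $\mathcal B=\iint\Phi(nz)\operatorname{tr}B$. The first term of (2.3) is at least $n\mathcal B$. Differentiating the weight produces
$$\frac{n'}2\iint\Phi(nz)\,z\cdot\big(\mathbf j(x)m(x')-m(x)\mathbf j(x')\big).$$
By (2.4), its absolute value is at most
$$C|n'|n^{-1}\mathcal B^{1/2}\le\tfrac\delta2n\mathcal B+Cn'^2/n^3.$$

Let $\chi_s=\chi(n(\cdot-s))$ and $m_s=\int\chi_s^2m$. Put $\zeta_s=m_s^{-1}\int\chi_s^2\mathbf j$, with $\zeta_s=0$ if $m_s=0$. Expanding the convolution that defines $\Phi$ gives
$$\mathcal B=\frac{2n^d}{\int\chi^4}\int m_s\int\chi_s^2|(\nabla-i\zeta_s)v|^2\,dx\,ds.$$
The inner integral equals $\|\nabla f_s\|_2^2+\int\chi_s(\Delta\chi_s)m$, where $f_s=\chi_se^{-i\zeta_s\cdot x}v$.

By (A1), $f_s\in\mathcal A$. So (A3) and the Gagliardo–Nirenberg inequality give
$$(1-\tfrac\delta2)\|\nabla f_s\|_2^2\ge\int\chi_s^r\big(c_0|v|^r-2G(v)\big),$$
with $c_0>0$ independent of $\chi$. Collecting all terms,
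$$\int_In\iint\Gamma(nz,v(x))\,m(x')\,dx\,dx'\,dt\lesssim\eta+\int_I\Big(n^3+\frac{n'^2}{n^3}\Big)dt,\tag{6.2}$$
where
$$\Gamma(z,w)=\big(p\operatorname{div}a(z)-4\Phi_1(z)\big)G(w)+2c_0\Phi_1(z)|w|^r.$$

Recall that $pd=4$. Fix $\chi$ close to the indicator function of a ball, so that $\Phi_1(0)$ is close to $1$. Then $\Gamma(z,w)\ge c_0|w|^r$ for $z$ near $0$, and $|\Gamma(z,w)|\lesssim|w|^r$ for all $z$.

### Choice of $n$

For a large parameter $\Lambda$, with all indices ranging over the blocks of $I$, define
$$\widetilde N_k=\max_l\ \min\Big\{N_l/\Lambda,\ \min_{k\wedge l\le i\le k\vee l}N_i\Big\}.$$
Then $N_k/\Lambda\le\widetilde N_k\le N_k$ and $\widetilde N_{k\pm1}\ge\min\{\widetilde N_k,N_{k\pm1}\}$. If two neighbouring values of $\widetilde N$ differ, the smaller therefore equals the corresponding value of $N$. Both are then comparable to $N_k$, uniformly in $\Lambda$.

For $b>0$, the set $\{\widetilde N_k>b\}$ is the union of those maximal runs of $\{N_k>b\}$ on which $N$ exceeds $\Lambda b$ somewhere. By (3.2), such a run has $\gtrsim\log\Lambda$ elements unless it is the whole window. So $\widetilde N$ crosses the level $b$ at most $C\,\#\{\widetilde N_k>b\}/\log\Lambda$ times. Integrating in $b$,
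$$\sum_k|\widetilde N_{k+1}-\widetilde N_k|\lesssim\frac1{\log\Lambda}\sum_k\widetilde N_k.\tag{6.3}$$

For $R\ge1$, let $n$ interpolate the values $n(t_k)=\widetilde N_k/R$ linearly, and be constant on the last block. On $J_k$ we have $n\sim\widetilde N_k/R$, and
$$\int_{J_k}n^3\lesssim\widetilde N_k/R^3,\qquad\int_{J_k}n'^2/n^3\lesssim R\,|\widetilde N_{k+1}-\widetilde N_k|.$$

For small $N_I$, the restrictions of $v$ to blocks lie, modulo symmetries, in a compact subset of $C_t\mathcal L\cap L^r$ that does not contain zero. Hence $\int_{J_k}\iint|v(x)|^rm(x')\gtrsim1$. Moreover, the part of this integral with $|x-x'|\gtrsim R/N_k$ tends to zero uniformly as $R\to\infty$.

For large $R$, the left side of (6.2) is therefore at least $c_1R^{-1}\sum\widetilde N_k$, with $c_1>0$ independent of $R$ and $\Lambda$. Using (6.3),
$$\Big(\frac{c_1}R-\frac C{R^3}-\frac{CR}{\log\Lambda}\Big)\sum_k\widetilde N_k\lesssim\eta.$$
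Choose $R$ large and then $\Lambda$ large. Since $\sum\widetilde N_k\ge1/\Lambda$, we obtain $1/(R\Lambda)\lesssim\eta$. This is false as $\eta\to0$.

Both cases are impossible. Hence $m_c=\infty$, and Theorem 3 is proved. ∎

## 7. Proof of Theorem 1

**Part 1.** Take $H=\ell^2$ and $G(v)=-\mu|v|^r/r$. Let
$$\mathcal A=\Big\{f=(f_j):\ \|f\|_2^2\le Z,\quad\Big\|\sum c_jf_j\Big\|_2^2\le\sum\min\{1,Z/j\}|c_j|^2\ \text{ for all }c\in\ell^2\Big\}.$$
The data in (1.2) belong to $\mathcal A$, because $\lambda_j\le\min\{1,Z/j\}$. For $f\in\mathcal A$, the operator $\gamma_f=\sum|f_j\rangle\langle f_j|$ belongs to $\mathcal D_Z$.

Property (A1) is immediate. All components of a solution solve the same linear equation with a real potential. So their Gram matrix is conserved, which gives (A2).

For (A3), note that a finite sequence in $[0,1]$ with sum at most $Z$ is a convex combination of $0$–$1$ sequences with at most $Z$ ones. Kinetic energy is linear in the eigenvalues of $\gamma_f$, and $\int\rho^{1+2/d}$ is convex in them. Truncation and monotone convergence give
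$$\|\nabla f\|_2^2=\operatorname{Tr}(-\Delta\gamma_f)\ge\kappa_Z\int|f|^r.$$
Thus (A3) holds with $\delta=1-\mu/\mu_Z$ if $0<\mu<\mu_Z$. It is trivial if $\mu\le0$.

For (A4) we use the orthonormal Strichartz inequality [FLLS, Theorem 1]. For orthonormal $\psi_j$ it states that
$$\Big\|\sum\lambda_j|e^{it\Delta}\psi_j|^2\Big\|_{L^{r/2}_{t,x}}\lesssim\|\lambda\|_{\ell^{(d+2)/(d+1)}}.$$
Let $\Pi_l$ project onto the first $l$ coordinates. For $f\in\mathcal A$, the operator $\gamma_{(1-\Pi_l)f}$ has norm at most $Z/l$ and trace at most $Z$. Therefore $\|e^{it\Delta}(1-\Pi_l)f\|_{L^r}\to0$ uniformly on $\mathcal A$.

If $u$ is a solution, $w=(1-\Pi_l)u$ solves $(i\partial_t+\Delta)w=-\mu|u|^pw$. Hence
$$\|w\|_{L^r([t_0,t])}\le\|e^{is\Delta}w(t_0)\|_{L^r_{s,x}}+C\big\||u|^pw\big\|_{L^{r'}([t_0,t])}.$$
Suppose $\|u\|_{L^r(I)}\le\Lambda$. Iterating over intervals on which $u$ is small in $L^r$ gives $\|w\|_{L^r(I)}\le C(\Lambda)\|e^{is\Delta}w(t_0)\|_{L^r}$. This proves (A4).

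Theorem 3 now gives the spacetime bound and scattering in $\mathcal L$. Scattering in trace norm follows from
$$\|\gamma_f-\gamma_{f'}\|_{\rm Tr}\le(\|f\|_2+\|f'\|_2)\|f-f'\|_2.$$

**Part 2.** By [FGL, Theorem 6(i),(ii)], $\kappa_Z$ is attained by an orthonormal family $\psi_j$. With $\rho=\sum|\psi_j|^2$, this family solves
$$(-\Delta-\mu_*\rho^{2/d})\psi_j=\epsilon_j\psi_j$$
for some $\mu_*>0$ and $\epsilon_j<0$. The Pohozaev identity reads $\sum\|\nabla\psi_j\|_2^2=\mu_*\frac d{d+2}\int\rho^{1+2/d}$, so $\mu_*=\mu_Z$.

For $\mu\ge\mu_Z$, the functions $U_j=(\mu_Z/\mu)^{d/4}e^{-i\epsilon_jt}\psi_j$ therefore give a stationary state in $\mathcal D_Z$. The pseudoconformal transform
$$|t|^{-d/2}e^{i|x|^2/(4t)}U(-1/t,x/t),\qquad t<0,$$
solves the same system, has the same Gram matrix, and blows up at $t=0$. ∎

## 8. Proof of Theorem 2

Take $H=L^2(\mathbb M)$. In this section $|\cdot|$ denotes the pointwise modulus. Let $\Pi_l$ project onto the first $l$ eigenfunctions of $A$, so that $\|1-\Pi_l\|_{X\to H}\to0$.

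Equation (1.3) is energy-subcritical. It has a unique solution in $C(\mathbb R;\mathcal H)$, which conserves mass and energy ([TV]; [Ca, §9.2]). It thus suffices to consider solutions with $\sup_t\|u(t)\|_{\mathcal H}\le E_0$.

**Step 1: a weak scattering norm.** The function $w=e^{itA}u$ solves
$$(i\partial_t+\Delta)w=\mathcal F(t,w),\qquad\mathcal F(s,v)=e^{isA}\big(|e^{-isA}v|^pe^{-isA}v\big).$$
Since $A$ has integer spectrum, $\mathcal F$ is $2\pi$-periodic in $s$. From $\|v\|_\infty^2\lesssim\|v\|_H\|v\|_X$ we get
$$\|\mathcal F(s,v)\|_X\lesssim\|v\|_H^{p/2}\|v\|_X^{1+p/2},\qquad\|\mathcal F(s,v)-\mathcal F(s,v')\|_H\lesssim(\|v\|_X+\|v'\|_X)^p\|v-v'\|_H.\tag{8.1}$$
A contraction argument in the metric of $L^r_{t,x}H$, together with uniqueness, shows that $w\in L^r_{t,x}X$ and $\nabla w\in L^r_{t,x}H$ locally in time. On any compact interval,
$$\|w\|_{L^rX}\lesssim E_0+\|w\|_{L^rH}^{p/2}\|w\|_{L^rX}^{1+p/2},\qquad\|\nabla w\|_{L^rH}\lesssim E_0+\|w\|_{L^rX}^p\|\nabla w\|_{L^rH}.$$
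By subdivision and continuity, $E_0$ and $\|w\|_{L^rH}$ control both left sides. A global bound on these gives scattering in $\mathcal H$, by Strichartz. It remains to prove $\|w\|_{L^rH}\le C(E_0)$.

**Step 2: the resonant system.** Define
$$G(v)=\frac1{2\pi r}\int_0^{2\pi}\!\!\int_{\mathbb M}|e^{-isA}v|^r\,dy\,ds,\qquad F(v)=\frac1{2\pi}\int_0^{2\pi}\mathcal F(s,v)\,ds.$$
The map $v\mapsto e^{-isA}v$ is bounded from $H$ to $L^r([0,2\pi]\times\mathbb M)$, since $2<r<4$. This follows by interpolating $L^2$ with Zygmund's $L^4$ estimate on $\mathbb T$ [Zy], or with the $L^6$ Strichartz estimate for the oscillator [Ca, §9.2]. Hölder's inequality now gives (1.4).

Let $\mathcal A=\{\|f\|_{L^2_xX}\le E_0\}$. Properties (A1) and (A3) are clear.

For (A2), first let $U$ solve (1.5) with data in $L^2_xD(A)$. Since $G(e^{isA}v)=G(v)$, the function $e^{isA}U$ is also a solution. Lipschitz dependence and difference quotients in $s$ give $AU\in S$ and $AF(U)\in L^{r'}$ locally in time. Differentiating the invariance of $G$ gives $\operatorname{Im}\langle F(v),Av\rangle=0$. Thus $\int\langle AU,U\rangle dx$ is conserved. For general data $f$, approximate by $\Pi_lf$ and use that $\mathcal A$ is closed.

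For (A4), note that $(1-\Pi_l)U\to0$ in $L^\infty_tL^2_x$ uniformly. Interpolate this with the $L^2_tL_x^{2d/(d-2)}$ bound.

By Theorem 3, every $\mathcal A$-valued solution of the resonant system satisfies
$$\|U\|_{L^r}^r\le C_{\mathcal A}\|U\|_2^2.\tag{8.2}$$

**Step 3: a Morawetz bound.** Identity (2.3) holds for $w$, with $G(v)$ replaced by $\frac1r\int|u|^rdy\ge0$. It is justified by mollifying in $x$, using Step 1. Take $a=\nabla\langle z\rangle$. Then $\nabla a\ge0$, and
$$-\Delta^2\langle z\rangle=(d-1)(d-3)\langle z\rangle^{-3}+6(d-3)\langle z\rangle^{-5}+15\langle z\rangle^{-7}.$$
With $m=\|w\|_H^2$, we obtain
$$\int_{\mathbb R}\iint\langle x-x'\rangle^{-7}m(t,x)m(t,x')\,dx\,dx'\,dt\lesssim E_0^4.\tag{8.3}$$

**Step 4: conclusion.** Fix $\Lambda$ with $\Lambda^r>C_{\mathcal A}E_0^2$, and suppose there is no uniform bound. Then there are solutions $w_n$ with $n$ disjoint intervals, on each of which the $L^rH$ norm equals $\Lambda$. On one of these intervals, $I_n$, the integral in (8.3) is $O(1/n)$.

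By Step 1, $w_n$ is bounded in $L^rX$ on $I_n$. So Lemma 3.1 applies after a time translation. Consider a profile $U$ on a nonempty interval, with rescaled solutions $U_n$ and scales $\lambda_n$. Along a subsequence there are three cases.

- *$\lambda_n\to0$.* Sobolev embedding gives $\|U_n(t)\|_{L^r_xH}\lesssim\lambda_n^{d/2-d/r}E_0\to0$. So $U=0$.
- *$\lambda_n$ has a limit in $(0,\infty)$.* The choice of $I_n$ and Fatou's lemma give $U=0$.
- *$\lambda_n\to\infty$.* The source of $U_n$ is $\mathcal F(s_n+\lambda_n^2t,U_n)$ for some $s_n$. We have $U_n\to U$ in $L^2_{\rm loc}H$, with a uniform bound in $L^rX$. By (8.1) and $p/r\le\frac12$, replacing $U_n$ by $U$ changes the source by $o(1)$ in $L^1_{\rm loc}H$. Moreover $(t,x)\mapsto\mathcal F(\cdot,U(t,x))$ is locally integrable with values in the continuous periodic $H$-valued functions. Periodic averaging therefore gives $\mathcal F(s_n+\lambda_n^2t,U)\to F(U)$ in distributions.

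Thus every nonzero profile is an $\mathcal A$-valued solution of the resonant system. By Lemma 3.1 and (8.2),
$$\Lambda^r\le C_{\mathcal A}\sum_j\|\phi^j\|_2^2\le C_{\mathcal A}E_0^2.$$
This contradicts the choice of $\Lambda$. ∎
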